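\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ass}{\operatorname{Ass}}
\newcommand{\HT}{\operatorname{ht}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\grade}{\operatorname{grade}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Ext}{\operatorname{Ext}}
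\newcommand{\Hom}{\operatorname{Hom}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Discu}[Thm]{Discussion}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}

\title{The local lifting problem: a criterion and counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grothendieck asked whether a property $\bP$ of formal fibers passes from $R/I$ to an $I$-adically complete Noetherian ring $R$.
We determine when this holds for semilocal rings.
Under the usual permanence conditions on $\bP$, it holds if and only if the non-$\bP$-loci can be defined by compatible nonzero ideals on every finite diagram of complete local rings and flat maps with geometrically $\bP$ fibers through the closed points.
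We show that it fails for the two properties on Grothendieck's list that remained open, $(R_k)$ and bounded codepth, even for universally catenary local domains.
It also fails for a property that satisfies all the permanence conditions, including deformation and localization.
Finally, we construct a local ring $R$ with geometrically $(R_k)$ formal fibers such that a formal fiber of $R[[t]]$ is not generically reduced.
\end{abstract}

\maketitle

The Jacobson radical of a ring $R$ is $\rad(R)$, and the maximal ideal of a local ring $R$ is $\fm_R$.
If $R$ is Noetherian and semilocal, $R^\wedge$ is its $\rad(R)$-adic completion.
Complete local and complete semilocal rings are always Noetherian.

The \emph{dimension} of a prime $\fp$ of $R$ is $\dim R/\fp$.
The \emph{codepth} of a Noetherian ring $R$ is $\sup_\fp(\dim R_\fp-\depth R_\fp)$.
A \emph{semilocalization} of $R$ is its localization at the complement of a finite nonempty union of primes.

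For a ring $A$ and a possibly infinite set $X$ of variables, $A(X)$ is the localization of $A[X]$ at the polynomials whose coefficients generate the unit ideal.
These polynomials are nonzerodivisors.
The maximal ideals of $A(X)$ are the extensions of those of $A$.

\section{Introduction}

Let $\bP$ be a property of Noetherian rings, and call a Noetherian semilocal ring a \emph{$\bP$-ring} if its formal fibers are geometrically $\bP$.
Our subject is the semilocal case of a question of Grothendieck \cite[IV, 7.4.8]{EGA}.

\begin{Ques}[local lifting problem, cf.\ {\cite[Problem 1.3]{Mur}}]\label{ques:lift}
Suppose that a Noetherian semilocal ring $R$ is complete with respect to an ideal $I$, and that $R/I$ is a $\bP$-ring.
Must $R$ be a $\bP$-ring?
\end{Ques}

We say that $\bP$ \emph{lifts} if the answer is always yes.
Without the semilocal hypothesis there is a counterexample of Nishimura \cite{Nis}.
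One then has to add openness conditions, as in Gabber's theorem on quasi-excellent rings \cite{KS}.

The properties that Grothendieck had in mind \cite[IV, 6.8.1 and 7.3.8]{EGA} are reduced, regular, normal, Cohen--Macaulay, $(S_k)$, $(R_k)$, and codepth at most $n$.
The first three lift by theorems of Marot \cite{Mar}, Rotthaus \cite{Rot}, and Nishimura \cite{Nis}.
Lyu \cite[Theorem 13.1]{Lyu} proved that the next two lift, as do the Gorenstein and complete intersection properties.
For $(R_k)$ there are only results under additional hypotheses, see \cite{Ion} and \cite[\S14]{Lyu}.

There are also three theorems that treat many properties at once.
Brezuleanu and Ionescu \cite{BI} assume that $\bP$ implies reducedness.
Murayama \cite[Theorem C]{Mur} assumes that $R/I$ is Nagata.
Lyu \cite[Theorem 9.5]{Lyu} assumes that the non-$\bP$-locus is defined by an ideal whose formation commutes with $\bP$-maps, and he constructs such ideals one property at a time.
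All three arguments use a positive answer to Grothendieck's localization problem for $\bP$.
To our knowledge, no counterexample to Question \ref{ques:lift} was known, nor was it known that any of these assumptions is needed.

Our first result is a necessary and sufficient condition for lifting.
It is a finite form of Lyu's assumption.

\begin{Def}\label{def:diagram}
Let $\psi:C\to C'$ be a flat map of complete local rings, not necessarily local, and let $\fq=\psi^{-1}(\fm_{C'})$.
We say that $\psi$ is \emph{$\bP$ at the closed point} if $C'/\fq C'$ is geometrically $\bP$ over $\kappa(\fq)$.

A \emph{$\bP$-diagram} is a finite directed graph with a complete local ring $C_v$ for each vertex $v$ and, for each edge $v\to v'$, a flat map $C_v\to C_{v'}$ that is $\bP$ at the closed point.
No commutativity is required.
An \emph{assignment} on the diagram is a family of nonzero ideals $\fc_v\subseteq C_v$ such that $V(\fc_v)$ is the non-$\bP$-locus of $C_v$ and $\fc_vC_{v'}=\fc_{v'}$ along every edge.
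\end{Def}

The conditions (I)--(V) below are recalled in Discussion \ref{discu:P}.
They say that $\bP$ holds for regular rings, is pointwise, descends along flat local maps, ascends along $\bP$-maps, and is open on complete local rings.

\begin{Thm}\label{thm:criterion}
Let $\bP$ satisfy {\upshape(I)--(V)}.
Then $\bP$ lifts if and only if every $\bP$-diagram admits an assignment.
\end{Thm}

This relates Grothendieck's two problems.
Say that $\bP$ \emph{satisfies localization} if a flat local map of complete local rings has geometrically $\bP$ fibers as soon as its closed fiber is geometrically $\bP$.

\begin{Cor}\label{cor:localization}
Let $\bP$ satisfy {\upshape(I)--(V)}.
If $\bP$ lifts, then $\bP$ satisfies localization.
If $\bP$ implies reducedness, the two conditions are equivalent.
\end{Cor}

The new part of the corollary is the first assertion; the converse for properties implying reducedness goes back to \cite{BI}.
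Next, we settle the two remaining entries of Grothendieck's list.

\begin{Thm}\label{thm:list}
Let $k\geq0$ and $r\geq 2$.
In every characteristic, there is a universally catenary Noetherian local domain $R$, complete with respect to an ideal $I$, of each of the following kinds.
\begin{enumerate}[label=$(\roman*)$]
\item\label{list:Rk} The formal fibers of $R/I$ are geometrically $(R_k)$, but the generic formal fiber of $R$ is not even $(R_0)$.
\item\label{list:codepth} The formal fibers of $R/I$ have codepth at most $1$, but the generic formal fiber of $R$ has codepth at least $r$.
\end{enumerate}
Thus $(R_k)$ lifts for no $k\geq0$, and ``codepth at most $n$'' lifts for no $n\geq1$.
\end{Thm}

Both properties are defective in other ways: $(R_k)$ does not satisfy localization \cite[Example 14.2]{Lyu}, and bounded codepth does not ascend.
One could therefore still hope that every well-behaved property lifts.
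This is also false, so the Nagata hypothesis in Murayama's theorem cannot be removed.
Call a Noetherian ring $A$ \emph{multiplicity-free} if $H^0_{\fp}(A_\fp)$ has length at most $1$ for every prime $\fp$.

\begin{Thm}\label{thm:axioms}
The property ``multiplicity-free'' satisfies {\upshape(I)--(V)} and localization.
It passes from $A/tA$ to $A$ when $A$ is local and $t\in\fm_A$ is a nonzerodivisor.
It does not lift.
\end{Thm}

The main use of lifting is to show that adic completions and power series rings of $\bP$-rings are $\bP$-rings.
For $(R_k)$, even this consequence fails.

\begin{Thm}\label{thm:powerseries}
For every $k\geq0$ there is a Noetherian local ring $R$ with geometrically $(R_k)$ formal fibers such that some formal fiber of $R[[t]]$ is not $(R_0)$.
\end{Thm}

The necessity in Theorem \ref{thm:criterion} and the counterexamples to lifting come from one construction, Theorem \ref{thm:glue}.
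Given finitely many flat maps $A_e\to B$, it produces an $I$-adically complete ring $R$ whose completion is a regular extension of $B$.
The formal fibers of $R/I$ see only the closed fibers of the maps, whereas every ideal of $R$ yields an ideal of $B$ that descends along all the maps simultaneously.
If the maps have no nontrivial ideal in common, the singularity of $B$ is forced into the generic formal fiber of $R$.

After the preliminaries in \S\ref{sec:prelim}, we treat a single map in \S\ref{sec:one} and glue in \S\ref{sec:glue}.
The transfinite choice of elements in \S\ref{sec:one} follows an idea of Heitmann \cite{Hei} and of Charters and Loepp \cite{CL}, who construct domains whose proper quotients are all complete.
In \S\ref{sec:descent} we show that an ideal of $R^\wedge$, once some embedded components are discarded, descends to $R$ if it does so at finitely many primes chosen in advance.
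The plan of descending an ideal modulo each power of $I$ is that of Rotthaus and Nishimura.
The reduction to finitely many complete local rings, with no restriction on embedded primes of the fibers, is new.
We prove the criterion in \S\ref{sec:criterion} and give the counterexamples in \S\S\ref{sec:examples}--\ref{sec:powerseries}.

\section{Properties and contents}\label{sec:prelim}

\begin{Discu}\label{discu:P}
A flat map of Noetherian rings is a \emph{$\bP$-map} if its fibers are geometrically $\bP$, that is, satisfy $\bP$ after every finite extension of the base field.
So a semilocal ring $R$ is a $\bP$-ring when $R\to R^\wedge$ is a $\bP$-map.
We number the permanence conditions as in \cite[Discussion 9.1]{Lyu}.
\begin{enumerate}[label=(\Roman*)]
\item Regular rings are $\bP$.
\item A ring is $\bP$ exactly when all its localizations at primes are.
\item $\bP$ descends along flat local maps.
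\item $\bP$ ascends along local $\bP$-maps.
\item The $\bP$-locus of a complete local ring is open.
\end{enumerate}
Under (I)--(IV), $\bP$-maps are stable under composition, and the $\bP$-locus of the target of a $\bP$-map is the preimage of that of the source.

We call $\bP$ \emph{basic} if it satisfies (I)--(III) and ascends along regular maps.
Conditions (I)--(IV) imply that $\bP$ is basic, and all properties on Grothendieck's list are basic.
For basic $\bP$ we use the following facts \cite[IV, \S7.3]{EGA}.
A $\bP$-map remains one after a base change essentially of finite type, or when followed by a regular map.
Finite algebras over $\bP$-rings are $\bP$-rings.
A semilocal ring $R$ is a $\bP$-ring if and only if the generic fiber of $C\to C^\wedge$ is $\bP$ for every finite $R$-algebra $C$ that is a domain.
\end{Discu}

\begin{Discu}\label{discu:tools}
We recall four facts about Noetherian rings.
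\begin{enumerate}[label=(\alph*)]
\item\label{tool:andre} (Andr\'e \cite{And}.) A flat local map with quasi-excellent source and geometrically regular closed fiber is regular.
\item\label{tool:ass} If $A\to B$ is flat and $M$ is a finite $A$-module, then $\Ass_B(M\otimes_AB)$ is the union of the sets $\Ass_B(B/\fq B)$ for $\fq\in\Ass_A(M)$.
Each $\fQ\in\Ass_B(B/\fq B)$ lies over $\fq$ and has $\depth B_\fQ=\depth A_\fq$ \cite[Theorems 23.2 and 23.3]{Mat}.
\item\label{tool:chev} (Chevalley.) In a complete local ring, a decreasing sequence of ideals with zero intersection is eventually contained in any given power of the maximal ideal.
\item\label{tool:limit} Let $A$ be $\fa$-adically complete, and let $\fb_n$ be ideals with $\fb_{n+1}+\fa^n=\fb_n$ for all $n$.
Then $\fb=\bigcap_n\fb_n$ satisfies $\fb+\fa^n=\fb_n$ for all $n$, by successive approximation.
\end{enumerate}
\end{Discu}

\begin{Lem}\label{lem:content}
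Let $B$ be a complete semilocal ring and $T$ a flat Noetherian $B$-algebra with $\rad(B)T\subseteq\rad(T)$.
For every subset $\fd\subseteq T$ there is a smallest ideal $\fd^\flat$ of $B$ with $\fd\subseteq\fd^\flat T$.
\end{Lem}
\begin{proof}
We may assume that $B$ is local with maximal ideal $\fm$.
The module $T/\fm^nT$ is free over $B/\fm^n$.
Taking coordinates, we find a smallest ideal $\fb_n\supseteq\fm^n$ with $\fd\subseteq\fb_nT$.
Minimality gives $\fb_{n+1}+\fm^n=\fb_n$.
By Discussion \ref{discu:tools}\ref{tool:limit} and Krull's intersection theorem, $\fd^\flat=\bigcap_n\fb_n$ works.
\end{proof}

\section{Subrings with prescribed formal fibers}\label{sec:one}

\begin{Discu}\label{discu:T}
Let $B$ be a complete semilocal ring.
Choose an infinite cardinal $\lambda\geq|B|$ with $\lambda^{\aleph_0}=\lambda$, and variables $\tau=(\tau_i)_{i<\lambda}$ and $w$.
The ring $B(\tau)$ is Noetherian \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}.
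Put
\[
T=B(\tau)^\wedge[[w]].
\]
This is a complete semilocal ring of cardinality $\lambda$, in which the $\tau_i$ are units.
It is local if $B$ is, and its formation commutes with passing to quotients of $B$.
The map $B\to T$ is faithfully flat, and regular by Andr\'e's theorem.

For every prime $\fq$ of $B$, the ideal $\fq T$ is prime.
Indeed, the normalization $C$ of $B/\fq$ is local and finite over $B$.
The ring $C\otimes_BT$ is local and normal, hence a domain, and it contains $T/\fq T$.

The derivations $\partial/\partial\tau_i$ extend to continuous $B$-derivations $\partial_i$ of $T$.
Every element of $T$ is the limit of a sequence in $B(\tau)[w]$, so it is killed by all but countably many of the $\partial_i$.
\end{Discu}

For the rest of this section, fix the semilocalization $B'$ of $B$ at pairwise incomparable primes $\fq_1,\ldots,\fq_l$.
Put $W=T\setminus\bigcup_j\fq_jT$ and $U=W^{-1}T$.
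The map $T\to U$ need not be injective.

\begin{Def}\label{def:generic}
A family $X$ of elements of $T$ is \emph{generic} for $B'$ if the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{gen:indep} For every $j$, the image of $X$ in $\kappa(\fq_jT)$ is algebraically independent over $\kappa(\fq_j)$, and $\kappa(\fq_jT)$ is separable over $\kappa(\fq_j)(X_0)$ for every finite subfamily $X_0$.
\item\label{gen:dense} For all $a\in T$ and $b\in W$, there is a unit $t\in T$ with $a+tb\in X$.
\end{enumerate}
\end{Def}

If $K\subseteq\bigcap_j\fq_j$ is an ideal of $B$, the image in $T/KT$ of a generic family is generic for $B'/KB'$.

\begin{Lem}\label{lem:generic}
Generic families exist.
If $X$ is generic, evaluation defines a faithfully flat map $B'(X)\to U$, and $B'(X_0)\to U$ is regular for every finite subfamily $X_0$.
\end{Lem}
\begin{proof}
Enumerate $T\times W$ as $(a_\alpha,b_\alpha)_{\alpha<\lambda}$.
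Recursively, choose an index $i(\alpha)$ such that $\partial_{i(\alpha)}$ kills $a_\alpha$, $b_\alpha$, and all $x_\beta$ with $\beta<\alpha$, and put
\[
x_\alpha=a_\alpha+\tau_{i(\alpha)}b_\alpha.
\]
Since $\lambda$ is uncountable, fewer than $\lambda$ indices are excluded at each step.
The family $X=(x_\alpha)$ satisfies \ref{gen:dense}.

The $\partial_i$ induce $\kappa(\fq_j)$-derivations of $L=\kappa(\fq_jT)$.
In $L$ we have $\partial_{i(\alpha)}x_\alpha=b_\alpha\neq0$ and $\partial_{i(\alpha)}x_\beta=0$ for $\beta<\alpha$.
So the $dx_\alpha$ are linearly independent in $\Omega_{L/\kappa(\fq_j)}$.
As $B\to T$ is regular, $L$ is separable over $\kappa(\fq_j)$.
Now \ref{gen:indep} follows from \cite[Theorems 26.5, 26.6 and 26.8]{Mat}.

For any generic $X$, condition \ref{gen:indep} gives maps $B'(X_0)\to U$ that are bijective on maximal ideals.
The induced local maps $B_{\fq_j}(X_0)\to T_{\fq_jT}$ are maps of flat $B_{\fq_j}$-algebras that become separable field extensions modulo $\fq_j$.
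They are flat by the fiberwise criterion \cite[Tag 00MP]{stacks}, and regular by Andr\'e's theorem.
Taking the colimit over $X_0$ shows that $B'(X)\to U$ is faithfully flat.
\end{proof}

\begin{Thm}\label{thm:one}
Let $X$ be generic for $B'$, and let $A\to B'$ be faithfully flat.
View $A(X)$ as a subring of $U$, let $R\subseteq T$ be its preimage, and put $W_0=R\cap W$.
Then the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{one:loc} $W_0^{-1}T=U$ and $W_0^{-1}R=A(X)$, and $T\to U/A(X)$ is surjective.
\item\label{one:noeth} $R$ is Noetherian and semilocal, and $R^\wedge=T$.
\item\label{one:P} If $\bP$ is basic and $A\to B'$ is a $\bP$-map, then $R$ is a $\bP$-ring.
\end{enumerate}
\end{Thm}
\begin{proof}
By Lemma \ref{lem:generic}, $A(X)\to B'(X)\to U$ is faithfully flat.
Hence it is injective, its cokernel is a flat $A(X)$-module, and the elements of $W_0$ are invertible in $A(X)$.

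Let $a\in T$ and $b\in W$.
There are units $t',t\in T$ such that $x'=t'b$ and $x=t'a+tb$ belong to $X$.
Since $x'\in W_0$, we get $W_0^{-1}T=U$.
Since $a/b=x/x'-t/t'$, the map $T\to U/A(X)$ is surjective.
So we have an exact sequence of $R$-modules
\[
0\longrightarrow R\longrightarrow T\longrightarrow U/A(X)\longrightarrow0.
\]
Localizing it at $W_0$ gives $W_0^{-1}R=A(X)$, which proves \ref{one:loc}.

It follows that $T/R$ is flat over $R$.
Thus $R\to T$ is faithfully flat and $R$ is Noetherian.
Every $y\in W_0$ acts bijectively on $T/R$, so
\begin{equation}\label{eq:quot}
R/yR=T/yT\qquad(y\in W_0).
\end{equation}
Take for $y$ a unit multiple of $w$.
Then $y\in\rad(R)$ by faithful flatness.
Applying \eqref{eq:quot} to the powers of $y$, we see that $R$ is semilocal and that its $y$-adic completion is the complete semilocal ring $T$.
This proves \ref{one:noeth}.

By \eqref{eq:quot}, the formal fiber over a prime $\fp$ that meets $W_0$ is $\kappa(\fp)$.
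The other formal fibers are the fibers of $A(X)\to U$.
For finite $X_0$, the composite $A(X_0)\to B'(X_0)\to U$ is a $\bP$-map followed by a regular map, hence a $\bP$-map.
Let $C$ be a finite $A(X)$-algebra that is a domain.
Then $C=C_0\otimes_{A(X_0)}A(X)$ for some finite $X_0$ and some finite $A(X_0)$-algebra $C_0\subseteq C$.
The generic fiber of $C\to C\otimes_{A(X)}U$ is a localization of that of $C_0\to C_0\otimes_{A(X_0)}U$, so it is $\bP$.
This proves \ref{one:P}.
\end{proof}

\section{Gluing along an ideal}\label{sec:glue}

We now impose several flat maps at once, each on the formal neighborhood of its own closed subset.

\begin{Thm}\label{thm:glue}
Let $B$ be a complete semilocal ring and let $r\geq1$.
For $1\leq e\leq r$, let $B_e$ be a semilocalization of $B$, let $(A_e,\fm_e)$ be a Noetherian local ring, and let $A_e\to B_e$ be a flat map with $\fm_eB_e\subseteq\rad(B_e)$.
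Let $T$ be the ring attached to $\tilde B=B[[s_1,\ldots,s_r]]$ in Discussion \ref{discu:T}.

Then there is a Noetherian semilocal subring $R\subseteq T$ with $R^\wedge=T$, complete with respect to an ideal $I$, such that the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{glue:P} If $\bP$ is basic and each $B_e/\fm_eB_e$ is geometrically $\bP$ over $A_e/\fm_e$, then $R/I$ is a $\bP$-ring.
\item\label{glue:ideal} Let $\fd$ be an ideal of $R$ and let $\fd^\flat\subseteq B$ be as in Lemma \ref{lem:content}.
Then $\fd^\flat B_e+\fm_e^nB_e$ is extended from $A_e$ for all $e$ and $n$.
\end{enumerate}
\end{Thm}

Note that $B\to T$ is regular and faithfully flat, and that primes of $B$ extend to primes of $T$.

\begin{proof}
\emph{Step 1: the finite levels.}
Consider the primes $(\fq,s_e)$ of $\tilde B$, where $1\leq e\leq r$ and $\fq$ is a prime of $B$ that becomes maximal in $B_e$.
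They are pairwise incomparable.
Let $B'$ be the semilocalization of $\tilde B$ at all of them, and $\tilde B_e$ the one at those of index $e$.
Let $U$ and $U_e$ be the corresponding semilocalizations of $T$.
Fix a family $X$ generic for $B'$.

Let $\fb_e\subseteq B$ be the preimage of $\fm_eB_e$, and define ideals of $\tilde B$ by
\[
K_n=\prod_{e=1}^r(\fb_e^n\tilde B+s_e^n\tilde B),\qquad\text{so that}\quad K_1^{2n}\subseteq K_n\subseteq K_1^n.
\]
The $e$-th factor lies in exactly those maximal ideals of $B'$ that have index $e$.
Hence $B'/K_nB'=\prod_e\tilde B_e/(\fm_e^n,s_e^n)$.
This ring is faithfully flat over
\[
A^{(n)}=\prod_eA_e^{(n)},\qquad A_e^{(n)}=A_e[s_e]/(\fm_e^n,s_e^n).
\]
Apply Theorem \ref{thm:one} to $\tilde B/K_n$, to $A^{(n)}$, and to the image of $X$.
We obtain a Noetherian semilocal subring $R_n\subseteq T/K_nT$ with completion $T/K_nT$, namely the preimage of $A^{(n)}(X)\subseteq U/K_nU$.

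\emph{Step 2: the maps $R_{n+1}\to R_n$ are surjective.}
Let $\fk$ be the kernel of $A^{(n+1)}\to A^{(n)}$, and write $\bar T=T/K_{n+1}T$ and $\bar U=U/K_{n+1}U$.
Then $\fk\bar U=K_n\bar U$.
Any lift to $\bar T$ of an element of $R_n$ maps into $A^{(n+1)}(X)+\fk\bar U$.
So it suffices to show that every element of $\fk\bar U$ is congruent modulo $A^{(n+1)}(X)$ to the image of an element of $K_n\bar T$.

Let $a\in\fk$ and $u\in\bar U$, and use Theorem \ref{thm:one}\ref{one:loc} for $R_{n+1}$.
There is $y\in W_0$ such that $ya$ is the image of some $c\in K_n\bar T$.
We can write $u/y=h+b$ with $h\in A^{(n+1)}(X)$ and $b\in\bar T$.
Then $au=yah+cb$, as required.

\emph{Step 3: the limit.}
Put $R=\lim R_n\subseteq T$, $I=\ker(R\to R_1)$, and $I_n=\ker(R_n\to R_1)$.
As completion is exact, $I_n$ generates $K_1T/K_nT$.
In particular $I_n^{2n}=0$.
For $N\geq n$ the ring $R_N/I_N^n$ has completion $T/K_1^nT$, so the surjection $R_N/I_N^n\to R_n/I_n^n$ is bijective.
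Thus the rings $R_n/I_n^n$ form an adic inverse system of Noetherian rings, with limit $R$.
By \cite[$0_{\mathrm I}$, 7.2.7 and 7.2.8]{EGA}, $R$ is Noetherian and $I$-adically complete, and $R/I^n=R_n/I_n^n$.
Therefore $R$ is semilocal and $R^\wedge=\lim T/K_1^nT=T$.

The maps $B_e/\fm_eB_e\to\tilde B_e/(\fm_e,s_e)$ are regular, because $B\to\tilde B/s_e\tilde B$ is.
Under the hypothesis of \ref{glue:P}, $A^{(1)}\to B'/K_1B'$ is therefore a $\bP$-map.
So $R/I=R_1$ is a $\bP$-ring by Theorem \ref{thm:one}\ref{one:P}.

\emph{Step 4: ideals.}
Fix $\fd$, $e$ and $n$.
Let $\fb$ be any ideal of $B_e$ containing $\fm_e^nB_e$, with preimage $\fb_0$ in $B$.
The associated primes of $T/\fb_0T$ are the $\fq T$ with $\fq\in\Ass(B/\fb_0)$, and they all survive in $U_e$.
So the preimage of $\fb U_e$ in $T$ is $\fb_0T$.
Together with Krull's intersection theorem, this gives
\begin{equation}\label{eq:test}
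\fd^\flat B_e\subseteq\fb\iff\fd U_e\subseteq\fb U_e\iff\fd U_e\subseteq(\fb,s_e^N)U_e\ \text{ for all }N\geq n.
\end{equation}

Let $N\geq n$.
The image of $R$ in $U_e/(\fm_e^N,s_e^N)$ lies in $H_N=A_e^{(N)}(X)$, which is a free module over the Artinian local ring $A_e/\fm_e^N$.
Let $J_N\subseteq A_e$ be the ideal generated by $\fm_e^N$ and by the coordinates, in some basis of $H_N$, of the images of the elements of $\fd$.
Consider the maps
\[
(B_e/\fb)\otimes_{A_e}H_N\longrightarrow\bigl((B_e/\fb)[s_e]/(s_e^N)\bigr)(X)\longrightarrow U_e/(\fb,s_e^N).
\]
The first is a localization at nonzerodivisors.
The second is faithfully flat by Lemma \ref{lem:generic}, since $B_e[s_e]/(s_e^N)\to\tilde B_e/(s_e^N)$ is faithfully flat.
So both are injective, and $\fd U_e\subseteq(\fb,s_e^N)U_e$ holds if and only if $J_NB_e\subseteq\fb$.
As $\fb$ was arbitrary, \eqref{eq:test} shows that
$\fd^\flat B_e+\fm_e^nB_e=\sum_{N\geq n}J_NB_e$.
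\end{proof}

\begin{Cor}\label{cor:domain}
In Theorem \ref{thm:glue}, let $B$ be local with irreducible spectrum, and let $B_e=B$ for all $e$.
Assume that $0$ is the only proper ideal $\fb$ of $B$ such that $\fb+\fm_e^nB$ is extended from $A_e$ for all $e$ and $n$.
Then $R$ is a universally catenary local domain, and $T_{\fm_BT}$ is a local ring of its generic formal fiber.
\end{Cor}
\begin{proof}
For the prime $\fd=R\cap\fm_BT$ we have $\fd^\flat\subseteq\fm_B$.
So $\fd^\flat=0$ by \ref{glue:ideal}, and $\fd=0$.
The extension to $T$ of the minimal prime of $B$ is a nilpotent prime ideal.
Hence $R^\wedge$ is equidimensional, and $R$ is universally catenary \cite[Theorem 31.6]{Mat}.
\end{proof}

\section{Descending ideals from the completion}\label{sec:descent}

The ideals of an assignment may have embedded primes, and these may change when the diagram is enlarged.
We first remove, compatibly with flat maps, all those outside a finite set that depends only on the radical.

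\begin{Def}\label{def:special}
Let $\fc$ be an ideal of a Noetherian ring $A$.
A prime $\fq\supseteq\fc$ is \emph{special} for $V(\fc)$ if $\depth A_\fq=\grade(\fc A_\fq,A_\fq)$.

Given $f\in A$, call $\fq\in\Ass(A/\fc)$ \emph{superfluous} if $f\in\fq$ or $\fq$ is not special for $V(\fc)$.
Let $\fe$ be the intersection of the superfluous primes, and put $\fc^\dagger=\bigcup_n(\fc:\fe^n)$.
\end{Def}

\begin{Lem}\label{lem:special}
In the situation of Definition \ref{def:special}, the following hold.
\begin{enumerate}[label=$(\roman*)$]
\item\label{sp:finite} Only finitely many primes are special for $V(\fc)$.
\item\label{sp:ass} Every associated prime of $A/\fc^\dagger$ is special for $V(\fc)$ and does not contain $f$.
Moreover $V(\fc^\dagger)\supseteq V(\fc)\setminus V(f)$.
\item\label{sp:flat} If $A\to B$ is a flat map of Noetherian rings, then $(\fc B)^\dagger=\fc^\dagger B$.
\end{enumerate}
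\end{Lem}
\begin{proof}
Let $\fq$ be special, and let $\underline x$ be a maximal regular sequence in $\fc A_\fq$, of length $g$.
Then $A_\fq/(\underline x)$ has depth $0$, and so does
\[
\Ext^g_A(A/\fc,A)_\fq\cong\Hom_{A_\fq}(A_\fq/\fc A_\fq,A_\fq/(\underline x)).
\]
Hence $\fq\in\Ass\Ext^g_A(A/\fc,A)$.
As $g$ is at most the number of generators of $\fc$, we get \ref{sp:finite}.

The associated primes of $A/\fc^\dagger$ are those of $A/\fc$ that contain no superfluous prime.
The minimal primes of $\fc$ are special, so \ref{sp:ass} follows.

Grade is preserved by flat local maps.
By Discussion \ref{discu:tools}\ref{tool:ass}, the superfluous primes of $\fc B$ are therefore exactly the associated primes of $B/\fq B$ for the superfluous primes $\fq$ of $\fc$.
Their intersection is the radical of $\fe B$.
This gives \ref{sp:flat}.
\end{proof}

\begin{Lem}\label{lem:dim}
Let $A\to B$ be a flat local map of complete local rings and $M$ a finite $A$-module.
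If all associated primes of $M$ have dimension at least $2$, so do all associated primes of $M\otimes_AB$.
\end{Lem}
\begin{proof}
We may assume $M=A/\fq$ with $\fq$ prime.
The normalization $C$ of $A/\fq$ is local, finite over $A$, and of depth at least $2$.
So $M\otimes_AB$ is contained in the finite $B$-module $C\otimes_AB$, which has depth at least $2$.
Apply \cite[Theorem 17.2]{Mat}.
\end{proof}

\begin{Thm}\label{thm:descent}
Let $R$ be a Noetherian semilocal ring that is $f$-adically complete, where $f\in R$.
Let $T=R^\wedge$ and let $Z\subseteq\Spec(T)$ be closed.
Then there is a finite set $\Pi\subseteq V(fT)$, with image $\Sigma$ in $\Spec(R)$, that has the following property.

Suppose given an ideal $\fc\subseteq T$ with $V(\fc)=Z$, and ideals $\fc_\fp\subseteq R_\fp^\wedge$ for $\fp\in\Sigma$, such that $\fc T_\fP^\wedge=\fc_\fp T_\fP^\wedge$ whenever $\fP\in\Pi$ lies over $\fp$.
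Then $\fc^\dagger$ is extended from $R$.
\end{Thm}
\begin{proof}
Let $\Pi_0$ be the set of minimal primes of the ideals $\fQ+fT$, where $\fQ$ is special for $Z$ and $f\notin\fQ$.
It is finite by Lemma \ref{lem:special}\ref{sp:finite}.
Let $\Sigma$ be its image in $\Spec(R)$, and put
\[
\Pi=\Pi_0\cup\bigcup_{\fp\in\Sigma}\Ass(T/\fp T).
\]
Given $\fc$ and the $\fc_\fp$, write $C=\fc^\dagger$ and $J_\fp=\fc_\fp^\dagger$.
By Lemma \ref{lem:special}\ref{sp:flat},
\begin{equation}\label{eq:compatible}
CT_\fP^\wedge=J_\fp T_\fP^\wedge\qquad(\fP\in\Pi,\ \fp=\fP\cap R).
\end{equation}

\emph{Step 1: approximating ideals.}
Fix $\fp\in\Sigma$ and a shortest primary decomposition of $J_\fp$.
No component has dimension $0$, since $f$ is a nonzerodivisor modulo $J_\fp$.
Let $J'_\fp$ be the intersection of the components of dimension $1$, an empty intersection being the unit ideal.
All associated primes of $J'_\fp/J_\fp$ have dimension at least $2$.

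The ideal $J'_\fp+f^nR_\fp^\wedge$ has finite colength.
So it is generated by its preimage $\fa_{\fp,n}$ in $R$, which is $\fp$-primary or equal to $R$.
The associated primes of $T/\fa_{\fp,n}T$ lie in $\Ass(T/\fp T)\subseteq\Pi$.
Checking at these primes by means of \eqref{eq:compatible}, we get $C\subseteq\fa_{\fp,n}T$.
Hence the decreasing sequence $\fa_n=\bigcap_{\fp\in\Sigma}\fa_{\fp,n}$ satisfies $C\subseteq\fa_nT$.

\emph{Step 2: $\bigcap_n\fa_nT_\fP^\wedge=CT_\fP^\wedge$ for every $\fP\in V(fT)$.}
Write $B=T_\fP^\wedge$, and suppose that $N=(\bigcap_n\fa_nB)/CB$ has an associated prime $\fz$.
Then $\fQ=\fz\cap T$ is associated to $T/C$, and $\fz$ is associated to $B/\fQ B$.
In particular $\fQ$ is special for $Z$ and $f\notin\fQ$.

Let $\fP^*$ be a minimal prime of $\fz+fB$, and let $\fP_1=\fP^*\cap T$.
The ring $B/\fQ B$ is the completion of an excellent local domain, so it is reduced, equidimensional and catenary.
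Hence $\HT(\fP^*/\fQ B)=\HT(\fP^*/\fz)=1$.
Going down gives $\HT(\fP_1/\fQ)\leq1$, and therefore $\fP_1\in\Pi_0$.

Let $\fp=\fP_1\cap R$ and $B^*=B_{\fP^*}^\wedge$.
We have flat local maps $R_\fp^\wedge\to T_{\fP_1}^\wedge\to B^*$.
By \eqref{eq:compatible}, $CB^*=J_\fp B^*$.
By Krull's intersection theorem, $\bigcap_n\fa_nB^*\subseteq J'_\fp B^*$.
Thus
\[
B^*/\fz B^*\hookrightarrow N\otimes_BB^*\hookrightarrow(J'_\fp/J_\fp)\otimes_{R_\fp^\wedge}B^*.
\]
The module on the left has dimension $1$, which contradicts Lemma \ref{lem:dim}.

\emph{Step 3: descent.}
We use Chevalley's theorem as in the comparison of symbolic and adic topologies, cf.\ \cite{Sch}.
Fix $m$, and let $Q$ be a primary component of $C+f^mT$, with radical $\fP$.
By Step 2 and Discussion \ref{discu:tools}\ref{tool:chev}, applied in $T_\fP^\wedge/CT_\fP^\wedge$, we have $\fa_nT_\fP^\wedge\subseteq QT_\fP^\wedge$ for large $n$.
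That is, $\fa_nT\subseteq Q$.
There are finitely many such $Q$, so by Step 1
\[
C+f^mT=(\fa_n+f^mR)T\qquad\text{for }n\gg0.
\]
Thus $C+f^mT=\fb_mT$ for an ideal $\fb_m$ of $R$.
Faithful flatness gives $\fb_{m+1}+f^mR=\fb_m$.
By Discussion \ref{discu:tools}\ref{tool:limit}, the ideal $\fb=\bigcap_m\fb_m$ satisfies $\fb T+f^mT=C+f^mT$ for all $m$.
As $f\in\rad(T)$, we conclude that $\fb T=C$.
\end{proof}

\section{The lifting criterion}\label{sec:criterion}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
\emph{Necessity.}
Assume that $\bP$ lifts, and let $(C_v)$ be a $\bP$-diagram.
By adding vertices and identity maps, and subdividing loops, we may assume that there is at least one edge and that no edge is a loop.

Put $B=\prod_vC_v$.
For an edge $e$ with map $\psi:C_v\to C_{v'}$, let $\fq=\psi^{-1}(\fm_{C_{v'}})$, and consider
\[
A_e=(C_v)_\fq\xrightarrow{\ (\mathrm{id},\psi)\ }B_e=(C_v)_\fq\times C_{v'}.
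\]
The target is a semilocalization of $B$, and the closed fiber is geometrically $\bP$.
Let $R$, $I$ and $T$ be given by Theorem \ref{thm:glue}.
Then $R/I$ is a $\bP$-ring, and hence so is $R$.

Both $B\to T$ and $R\to T$ are now faithfully flat $\bP$-maps.
By (V), the non-$\bP$-locus of $B$ is defined by a radical ideal $\fn$.
That of $T$ is then defined by the radical ideal $\fn T$.
By \cite[Tag 02JY]{stacks}, that of $R$ is closed, and defined by a radical ideal $\fd$.
For some $N$ we have $\fn^NT\subseteq\fd T\subseteq\fn T$, and hence $\fn^N\subseteq\fd^\flat\subseteq\fn$.
Write $\fd^\flat=\prod_v\fc_v$.
Then $V(\fc_v)$ is the non-$\bP$-locus of $C_v$.

For an edge as above, Theorem \ref{thm:glue}\ref{glue:ideal} says that
\[
\fc_vC_{v'}+\fq^nC_{v'}=\fc_{v'}+\fq^nC_{v'}\qquad\text{for all }n.
\]
So $\fc_vC_{v'}=\fc_{v'}$.
Finally, suppose that $\fc_v=0$.
Then $\fd$ maps to zero in a local factor of $T$, so $\fd R_\fm=0$ for some maximal ideal $\fm$.
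The ring $R_\fm$ is then reduced and has empty $\bP$-locus.
At a minimal prime this contradicts (I).
Thus $(\fc_v)$ is an assignment.

\emph{Sufficiency.}
Assume that every $\bP$-diagram admits an assignment, and let $R$ and $I$ be as in Question \ref{ques:lift}.
By induction on the number of generators, we may assume $I=fR$.
The hypotheses pass to finite $R$-algebras.
So we may assume that $R$ is a domain and $f\neq0$, and it suffices to show that the generic fiber of $R\to T=R^\wedge$ is $\bP$.

Let $Z$ be the non-$\bP$-locus of $T$, and take $\Pi$ and $\Sigma$ from Theorem \ref{thm:descent}.
Consider the maps
\[
T\longrightarrow T_\fP^\wedge\longleftarrow R_\fp^\wedge\qquad(\fP\in\Pi,\ \fp=\fP\cap R),
\]
where each left arrow is viewed as a map from one local factor of $T$.
The fiber of a left arrow through the closed point is $\kappa(\fP)$.
The closed fiber of a right arrow is the completion of $(T/\fp T)_\fP$.
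The latter ring is geometrically $\bP$ over $\kappa(\fp)$, because $f\in\fp$.
It is excellent, so its completion is geometrically $\bP$ as well.

These maps, together with all local factors of $T$, therefore form a $\bP$-diagram.
An assignment on it gives ideals $\fc\neq0$ and $\fc_\fp$ as in Theorem \ref{thm:descent}.
So $\fc^\dagger=\fb T$ for an ideal $\fb$ of $R$, and $\fb\neq0$ since $\fc\subseteq\fc^\dagger$.
By Lemma \ref{lem:special}\ref{sp:ass}, $Z\subseteq V(f\fb T)$.
Hence $Z$ does not meet the generic fiber.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:localization}]
Assume that $\bP$ lifts.
Let $A\to B$ be a flat local map of complete local rings with geometrically $\bP$ closed fiber, and let $A'$ be a finite $A$-algebra that is a domain.
The maps from $A'$ to the local factors of $A'\otimes_AB$ form a $\bP$-diagram.
Since it has an assignment, the $\bP$-locus of $A'\otimes_AB$ is the preimage of that of $A'$.
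In particular, it contains the generic fiber.
As $A'$ was arbitrary, $A\to B$ is a $\bP$-map.

Conversely, assume that $\bP$ satisfies localization and implies reducedness.
A map that is $\bP$ at the closed point factors as $C\to C_\fq^\wedge\to C'$, a composite of $\bP$-maps.
Being flat with reduced fibers, it extends radical ideals to radical ideals.
The radical ideal of the non-$\bP$-locus is nonzero, by (I) as above.
So these ideals form an assignment on any $\bP$-diagram.
\end{proof}

\section{Properties that do not lift}\label{sec:examples}

Fix a field $L$.
For $n\geq1$ put
\[
F_n=L[[y,z_1,\ldots,z_n]]/(y^2,yz_1,\ldots,yz_n).
\]
This ring has dimension $n$, its punctured spectrum is geometrically regular over $L$, and its largest ideal of finite length is $Ly$.
So $F_n$ is geometrically $(R_{n-1})$, geometrically multiplicity-free, and of codepth $n$.

\begin{proof}[Proof of Theorem \ref{thm:list}]
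For \ref{list:Rk}, take $n>k$ and
\[
B=L[[x,y,z_1,\ldots,z_n]]/\bigl(x^2,\ y^2,\ (x-y)z_1,\ldots,(x-y)z_n\bigr),
\]
with its subrings $A_1=L[x]/(x^2)$ and $A_2=L[y]/(y^2)$.
Decompose $B$ according to the monomials in the $z_i$.
The monomial $1$ contributes $A_1\otimes_LA_2$, and each other monomial contributes $(A_1\otimes_LA_2)/(x-y)$.
All these pieces are free over $A_1$ and over $A_2$.
So $B$ is flat over both rings, and both closed fibers are isomorphic to $F_n$.

The proper ideals extended from $A_1$ are $0$ and $xB$, and those extended from $A_2$ are $0$ and $yB$.
As $xB\neq yB$ and $\fm_1^2=\fm_2^2=0$, Corollary \ref{cor:domain} applies.
We get a universally catenary local domain $R$, complete with respect to $I$.
By Theorem \ref{thm:glue}\ref{glue:P}, the formal fibers of $R/I$ are geometrically $(R_k)$ and geometrically multiplicity-free.
The local ring of $B$ at its minimal prime has length $2$, so $B$ is not $(R_0)$.
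Neither is its faithfully flat extension $T_{\fm_BT}$, which is a local ring of the generic formal fiber of $R$.

For \ref{list:codepth}, let $B$ be the completed tensor product over $L$ of $r$ copies of $F_1$.
It has irreducible spectrum, dimension $r$ and depth $0$.
Let $A_e\subseteq B$ be the completed tensor product of all copies but the $e$-th.
Then $A_e\to B$ is flat with closed fiber $F_1$.
Let $\rho_e:B\to A_e\subseteq B$ be the retraction that kills the variables of the $e$-th copy.

Let $\fb$ be a proper ideal of $B$ such that $\fb+\fm_e^nB$ is extended from $A_e$ for all $e$ and $n$.
Then $\fb+\fm_e^nB=\rho_e(\fb)B+\fm_e^nB$ for all $n$, so $\fb=\rho_e(\fb)B$.
It follows that $\fb=\rho_1\cdots\rho_r(\fb)B$, which is zero because $\rho_1\cdots\rho_r$ is the projection to $L$.
So Corollary \ref{cor:domain} applies again.
The formal fibers of $R/I$ have codepth at most $1$, while $T_{\fm_BT}$ has dimension $r$ and depth $0$.
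\end{proof}

\begin{Rem}
Lyu \cite[Theorem 14.6]{Lyu} lifts $(R_0)$ for universally catenary $R$ under a further hypothesis: every finite $R$-algebra that is a domain of dimension at least $2$ has a finite extension domain that is regular at some nonzero prime.
By Theorem \ref{thm:list}\ref{list:Rk}, this hypothesis cannot be omitted.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{thm:axioms}]
Conditions (I) and (II) are clear.
The complement of the multiplicity-free locus is a union of sets $V(\fp)$ for certain associated primes $\fp$, which gives (V).
Let $A\to B$ be flat and local, and let $\fP\in\Spec(B)$ lie over $\fp$.
Then
\[
H^0_\fP(B_\fP)=H^0_\fP\bigl(H^0_\fp(A_\fp)\otimes_{A_\fp}B_\fP\bigr).
\]
If $\fP$ is minimal over $\fp B$, the length of this module is at least that of $H^0_\fp(A_\fp)$.
This gives (III).
If $A$ is multiplicity-free, the module is zero or isomorphic to $H^0_\fP(B_\fP/\fp B_\fP)$.
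This gives (IV).

Next, let $A$ be local and let $t\in\fm_A$ be a nonzerodivisor such that $A/tA$ is multiplicity-free.
Let $\fq\in\Ass(A)$ and $N=H^0_\fq(A)$, and let $\fp$ be minimal over $\fq+tA$.
Since $\Ass(A/N)\subseteq\Ass(A)$, the element $t$ is a nonzerodivisor on $A/N$.
So $N/tN$ embeds in $A/tA$.
The nonzero module $(N/tN)_\fp$ has finite length, hence length $1$.
Thus $N_\fp$ is isomorphic to a quotient ring of $A_\fp$ whose maximal ideal is generated by the nonzerodivisor $t$.
That ring is a discrete valuation ring, so $N_\fq$ has length $1$.
Hence $A$ is multiplicity-free.

Murayama \cite[Theorem B]{Mur} proves the following for every property $\bP$ that satisfies (I)--(IV) and deforms in this way: a flat local map whose source is a $\bP$-ring and whose closed fiber is geometrically $\bP$ is a $\bP$-map.
In particular, localization holds.

Finally, multiplicity-free rings are $(R_0)$.
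So the ring constructed in the proof of Theorem \ref{thm:list}\ref{list:Rk} shows that the property does not lift.
\end{proof}

This example uses embedded points in the fibers.
We do not know whether localization alone suffices for lifting when $\bP$ satisfies (I)--(V) and implies $(S_1)$.

\section{Power series rings}\label{sec:powerseries}

\begin{proof}[Proof of Theorem \ref{thm:powerseries}]
We modify \cite[Example 14.2]{Lyu} so that the bad fiber lies over a transcendental curve.
Let $A=\bC[u,v]_{(u,v)}$ and $g=v-e^u+1\in A^\wedge$.
Then $gA^\wedge$ is a prime ideal with $gA^\wedge\cap A=0$.
Take $m>k$, and put
\[
O=A^\wedge[[x_1,\ldots,x_m]],\qquad\fa=(x_1^2-g,x_2,\ldots,x_m,z+u)\subseteq O[[z]],
\]
\[
B=O[[z]]/z\fa,\qquad D=O[[z]]/\fa=A^\wedge[x_1]/(x_1^2-g).
\]
The ring $D$ is regular, finite flat over $A^\wedge$, and \'etale over $A^\wedge[1/g]$.
The exact sequence $0\to D\xrightarrow{z}B\to O\to0$ shows that $B$ is flat over $A$.

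We claim that $A\to B$ is an $(R_k)$-map.
As the characteristic is zero, it suffices to show that $E=B_\fP/\fp B_\fP$ is regular or has dimension at least $m$ whenever $\fP\in\Spec(B)$ lies over $\fp\in\Spec(A)$.
There are three cases.
\begin{enumerate}
\item If $\fa\not\subseteq\fP$, then $B_\fP$ is a localization of $O$, and $A\to O$ is regular.
\item If $z\notin\fP$, then $B_\fP=D_\fP$ and $u\notin\fP$.
For $\fp=0$, the ring $E=D_\fP$ is regular.
For $\fp\neq0$, the prime $\fP\cap A^\wedge$ has height $1$ and differs from $gA^\wedge$.
So $D$ is \'etale over $A^\wedge$ at $\fP$, and $E$ is regular.
\item If $\fP$ contains $z$ and $\fa$, then $E$ surjects onto $O_\fP/\fp O_\fP$.
The sequence $x_1^2-g,x_2,\ldots,x_m$ lies in $\fP$.
It is regular on $O/\fm_AO$, hence on $O/\fp O$ by \cite[Corollary to Theorem 22.5]{Mat}.
So $\dim E\geq m$.
\end{enumerate}

Apply Theorem \ref{thm:one} to $A\to B'=B$.
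We get a local $(R_k)$-ring $R\supseteq A$ with completion $T$, whose localization at $R\cap\fm_BT$ is $A(X)$.
Let $R^*\subseteq T$ be the $u$-adic completion of $R$.
It is a quotient of $R[[t]]$, so it suffices to show that $R^*$ is not an $(R_0)$-ring.

Note that $g\in R^*$.
Let $\fp=R^*\cap\fm_BT$ and $U=T_{\fm_BT}$.
Since $R^*_\fp/uR^*_\fp=A(X)/uA(X)$, the maximal ideal of $R^*_\fp$ is generated by $u$ and $g$.
The ring $(U/gU)[1/z]$ is faithfully flat over
\[
(B/gB)[1/z]=\bC((u))[x_1]/(x_1^2).
\]
So it is nonzero, $u$ is invertible in it, and none of its local rings is reduced.
In particular $u$ is not nilpotent in $R^*_\fp/gR^*_\fp$, which is therefore a discrete valuation ring with uniformizer $u$.
The formal fiber of $R^*$ over the prime $R^*\cap gR^*_\fp$ thus has $(U/gU)[1/z]$ as a localization.
Hence it is not $(R_0)$.
\end{proof}

\end{document}
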